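\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, amsfonts}
\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\gr}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The coefficient body and the Brownian loop]{The coefficient body of univalent functions and the Brownian loop}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the body $V_N$ of all coefficient vectors $(a_2,\ldots,a_N)$ of univalent functions $z+a_2z^2+\ldots$ in the unit disc, we find the limit of the normalized volume measure. For every continuous $\psi$,
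\[
\lim_{N\to\infty}\frac1{|V_N|}\int_{V_N}\psi(a_2,\ldots,a_m)=\mathbb E\,\psi(A_2,\ldots,A_m),
\]
where $z+A_2z^2+\ldots$ is the normalized Riemann map onto the region enclosed by a planar Brownian loop. Thus Werner's measure on self-avoiding loops is a limit of Lebesgue measures on Taylor coefficients. We deduce the limit law of the Koebe radius for functions with $N$ prescribed coefficients, the limiting share of bounded functions in $V_N$, and the limit $1/k$ for the mean of $|a_k|^2$. The paper ends with three conjectures.
\end{abstract}

\maketitle

\section{Introduction}

The general coefficient problem for the class $S$ of univalent functions $f(z)=z+a_2z^2+\ldots$ in the unit disc $\DD$ asks for a description of the compact sets
\[
V_N=\{(a_2,\ldots,a_N): f\in S\}\subset\CC^{N-1}.
\]
Schaeffer and Spencer \cite{SS} characterized the boundary points of $V_N$ by quadratic differentials and computed $V_3$. De Branges \cite{dB} proved that $|a_k|\le k$. No usable description of $V_N$ is known for large $N$.

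Covering theorems in finite dimensions meet a similar obstacle. Dmitrishin, Smorodin and Stokolos \cite{DSS} solved an extremal problem for real polynomials and conjectured that the Koebe radius for univalent polynomials of degree $N$ equals
\[
\frac14\sec^2\frac{\pi}{N+2}.
\]
Solyanik \cite{So}, building on work of Brandt, proved this for real coefficients. He also showed that the radius for complex coefficients is smaller for all $N\ge3$, and that for $N=4$ it is an algebraic number of degree 148.

All these results concern extremal functions. We do not compute new extremal values here. We ask instead about the bulk of the coefficient body, and that question has an exact answer.

\begin{problem}\label{p1}
Let $(a_2,\ldots,a_N)$ be uniformly distributed in $V_N$. Find the limit law, as $N\to\infty$, of a univalent function with these coefficients, and of the set covered by all such functions.
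\end{problem}

For the convex bodies of the classical moment problems, the volume concentrates near a single point \cite{CKS,GNRW}. We show that the limit in Problem~\ref{p1} is random, and that it is the measure on loops studied by Werner \cite{W}. He proposed regarding it as a ``conformal Haar measure'' \cite{W2}. Kontsevich and Suhov \cite{KS} connected it with Malliavin's search for a canonical measure on $S$; see also \cite{BJ,CP}. To our knowledge, its relation to the volume of $V_N$ is new.

\section{Auxiliary results}

Throughout, $N$ is large, and the positive constants $c,C$ do not depend on $N$. We write $B(w,r)$ for an open disc, $|\cdot|$ for Lebesgue measure, and $\|\cdot\|$ for the supremum norm on $\DD$. Dyadic numbers are powers of $1/2$. We use freely the distortion theorems and the Loewner equation \cite{P}, as well as conformal invariance of Brownian motion and the Beurling estimate \cite{L}.

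Let $\UU$ be the set of univalent $f:\DD\to\CC$ with $f(0)=0$. A \emph{jet} is a polynomial $x=x_1z+\ldots+x_Nz^N$ with $x_1\ne0$. Jets form a group under composition modulo $z^{N+1}$. Put
\[
d\mu_N=\frac1{|V_N|}\,\frac{d^2x_1}{2\pi|x_1|^2}\prod_{k=2}^Nd^2(x_k/x_1).
\]
Composition on either side is triangular in the coefficients. Computing the Jacobians gives, for every conformal germ $g$ fixing $0$,
\begin{equation}\label{haar}
\mu_N(g\circ A)=\mu_N(A),\qquad \mu_N(A\circ g)=|g'(0)|^{N(N-1)}\mu_N(A).
\end{equation}

An \emph{extension} of $x$ is a function in $\UU$ whose Taylor polynomial is $x$. We identify $V_N$ with the jets that have an extension and $x_1=1$. Let $\JJ_R$, $R\ge2$, be the set of jets that have an extension and satisfy $1/R\le|x_1|\le R$. Then $\mu_N(\JJ_R)=2\log R$. Fix a Borel choice of extensions $f_x$ on $V_N$, and put $f_{\alpha x}=\alpha f_x$ for $\alpha\ne0$. The sets of jets used below are analytic sets, and so are measurable.

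For $f\in\UU$ let
\[
G_f(w)=N\log\frac1{|f^{-1}(w)|}\ \text{ on } f(\DD),\qquad G_f=0\ \text{ elsewhere},
\]
and write $G_x=G_{f_x}$. We write $f\sim_Lg$ if every $w\neq0$ with $\max(G_f(w),G_g(w))>L$ lies in both images and satisfies $g^{-1}(w)=e^\xi f^{-1}(w)$ with $|\xi|\le L/N$. This implies $|G_f-G_g|\le L$. Also, $f\sim_Lg\sim_{L'}h$ implies $f\sim_{L+L'}h$.

We begin by showing that a jet determines its extensions except within distance about $1/N$ of the circle.

\begin{lemma}\label{l1}
{\rm(a)} There is an absolute constant $L_0\ge1$ such that $f\sim_{L_0}g$ for any two extensions of one jet. Moreover, if $|z|\le e^{-L_0/N}$, then $g(z)=f(z')$ with
\begin{equation}\label{fine}
|z'-z|\le C|z|^{N+1}/N,\qquad |f'(z')/g'(z)-1|\le C|z|^N.
\end{equation}
{\rm(b)} If $\phi\in\UU$ maps $\DD$ into $\DD$ and $\phi'(0)\ge e^{-L/N^2}$, then $f\sim_{1+4L}f\circ\phi$.
\end{lemma}

\begin{proof}
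(a) Let $h=\log(g'/f')$. Then $|h'|\le12/(1-|z|^2)$, and $h'$ vanishes to order $N-1$ at $0$. The Schwarz lemma in $|z|\le e^{-1/N}$ gives $|h'|\le CN|z|^{N-1}$, so $|h|\le C|z|^N$ there. For such $z$ and $u\ge0$, the distortion theorem gives $|f'(ze^{-u})|\le(1+2Nu)^6|f'(z)|$. Integrating $g'-f'$ along the radius, we get
\[
|g(z)-f(z)|\le C|z|^{N+1}|f'(z)|/N.
\]
Koebe's theorem in a disc about $z$ now provides $z'$, and the bounds on $h$ and $f''/f'$ give the second inequality. The roles of $f$ and $g$ can be exchanged.

(b) The function $\log(z/\phi(z))$ has nonnegative real part, and its value at $0$ is at most $L/N^2$. Hence its modulus is at most $4L/N$ for $|z|\le e^{-1/N}$. In particular, $\phi(e^{-1/N}\DD)\supset e^{-(1+4L)/N}\DD$.
\end{proof}

Put $W_x=\{G_x>L_0\}$ and $X_x=\{G_x\le1\}$. By Lemma~\ref{l1}, every extension $g$ of $x$ satisfies
\begin{equation}\label{core}
\{G_g>2L_0\}\subset W_x\subset g(\DD).
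\end{equation}

\begin{lemma}\label{l2}
Let $f_N\sim_Cg_N$ along a sequence $N\to\infty$, and suppose that $\|f_N(e^{-L/N}\cdot)-F\|\to0$ for one $L>0$. Then $\|g_N(e^{-L'/N}\cdot)-F\|\to0$ for every $L'>0$. In particular, $G_{g_N}(w)\to0$ for $w\notin F(\overline\DD)$.
\end{lemma}

\begin{proof}
The function $F$ is uniformly continuous, so Cauchy's estimate gives $f_N'=o(N)$ uniformly in $|z|\le e^{-(L+1)/N}$. By distortion, the same holds in $|z|\le e^{-L'/N}$. This proves the claim when $g_N=f_N$. The definition of $\sim_C$ transfers it to $g_N$ for large $L'$, and the first argument then extends it to all $L'$.
\end{proof}

The next two lemmas show that a value can be omitted at a bounded cost in measure. Let $\zeta_j=e^{2\pi ij/N}$ and
\[
p_j(z)=\frac{\zeta_j+(1-1/N)z}{\zeta_j-(1-1/N)z}.
\]
Let $\phi_{j,t}$, $t\ge0$, be the semigroup of self-maps of $\DD$ generated by $-N^{-2}zp_j(z)$. Thus $\phi_{j,t}'(0)=e^{-t/N^2}$.

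\begin{lemma}\label{l3}
There is an absolute constant $\beta_0>0$ with the following property. Let $|z_0|=e^{-\beta/N}$, $0<\beta\le\beta_0$, $|\arg(z_0/\zeta_j)|\le\pi/N$ and $t\ge(\beta/\beta_0)^2$. Then the jet of $\phi_{j,t}$ has an extension with values in $\DD\setminus\{z_0\}$.
\end{lemma}

\begin{proof}
Take $j=0$, and put $v(z)=1+2\sum_{k=1}^{2N}\min(1,2-k/N)z^k$. On the circle, $\Re v$ is the de la Vall\'ee Poussin kernel, and $\Re p_0$ is a Poisson kernel. So for $|s|\le\pi$,
\[
\Re v(e^{is})\le C\min(N,N^{-1}s^{-2})\le C'\,\Re p_0(e^{is}).
\]
Hence there is an absolute $\gamma\in(0,1]$ such that $p_0(z)-\gamma v(z/\zeta)$ has positive real part in $\DD$ whenever $|\zeta|=1$ and $|\arg\zeta|\le10/N$. Its modulus is at most $5N$. The function
\[
p(z,\zeta)=p_0(z)-\gamma v(z/\zeta)+\gamma\frac{\zeta+z}{\zeta-z}
\]
has positive real part and agrees with $p_0$ modulo $z^{N+1}$.

Solve $\dot z=N^{-2}zp(z,z/|z|)$ with $z(0)=z_0$. The last term of $p$ is real on the trajectory, so $|\arg z|\le10/N$ up to time 1. The quantity $u=-N\log|z|$ satisfies $\dot u\le-\gamma/u$. With $\beta_0=\sqrt{2\gamma}$, the trajectory therefore reaches the circle at a time $t_*\le(\beta/\beta_0)^2$.

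Put $P_s=p(\cdot,z(s)/|z(s)|)$ for $s<t_*$, and $P_s=p_0$ afterwards. Consider the Loewner flow $\dot g_s=N^{-2}g_sP_s(g_s)$, $g_0(z)=z$. The map $g_t$ sends a subdomain of $\DD\setminus\{z_0\}$ conformally onto $\DD$. Its jet depends only on $P_s$ modulo $z^N$. So $g_t^{-1}$ is the required extension.
\end{proof}

For a set of jets $A$ and a finite set $E\subset\CC$, let $A^{E,L}$ consist of the jets of those $g\in\UU$ that omit $E$ and satisfy $g\sim_Lf_x$ for some $x\in A$. Note that then $|g'(0)/x_1|=1+O(L/N)$.

\begin{lemma}\label{l4}
Let $0<\beta\le L$. Suppose that each $x\in A$ has an extension $f$ omitting $E$ with $G_f(w)\le\beta$, but has no extension omitting $E'=E\cup\{w\}$. Then
\[
\mu_N(A)\le C\beta\,\mu_N(A^{E',C}),\qquad C=C(L).
\]
\end{lemma}

\begin{proof}
Such an $f$ takes the value $w$ at some $z_0$. For $0\le j<N$ and $\tau=\beta,\beta/2,\ldots$, let $A_{j,\tau}$ consist of the $x\in A$ for which $f$ can be chosen with $|\arg(z_0/\zeta_j)|\le\pi/N$ and $\tau/2<G_f(w)\le\tau$. We construct sets $A'_{j,\tau}\subset A^{E',C}$ with
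\begin{equation}\label{quad}
\mu_N(A_{j,\tau})\le C\tau^2\mu_N(A'_{j,\tau}).
\end{equation}

If $\tau>\beta_0$, take $A'_{j,\tau}=A_{j,\tau}\circ\phi$, where $\phi$ is the Riemann map onto $\DD\setminus\overline B(\zeta_j,(L+4)/N)$. Since $\phi'(0)\ge e^{-C/N^2}$, the claim follows from \eqref{haar} and Lemma~\ref{l1}.

If $\tau\le\beta_0$, take $A'_{j,\tau}=\bigcup_{1\le t\le2}A_{j,\tau}\circ\phi_{j,t}$. This lies in $A^{E',C}$ by Lemmas \ref{l1} and~\ref{l3}. Suppose that $y=x\circ\phi_{j,t}=x'\circ\phi_{j,t'}$ with $x,x'\in A_{j,\tau}$ and $t>t'$. Then $x'=x\circ\phi_{j,t-t'}$ has no extension omitting $E'$, so $t-t'<(\tau/\beta_0)^2$ by Lemma~\ref{l3}. Thus each $y$ arises from a set of $t$ of length at most $C\tau^2$. Integrating \eqref{haar} over $t$ gives \eqref{quad}.

Now let $y\in A'_{j,\tau}$. The corresponding $f$ satisfies $f\sim_{L'}f_y$ with $L'=L'(L)$. Put $Q=L+L'+1$. The set $K=\{G_y\ge Q\}$ contains $\{G_f\ge2Q\}$ and does not contain $w$. Brownian motion from $z_0$ leaves the box
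\[
e^{-2Q/N}<|z|<1,\qquad|\arg(z/\zeta_j)|<10/N
\]
through its inner side with probability at least $c\tau$. On this event, its image under $f$ first hits $K$ at a point $f_y(z)$ with $|z-\zeta_j|\le C/N$.

Let $\omega_j$ be the harmonic measure of this arc of $\partial K$ seen from $w$. It depends only on $y$ and $j$. We have shown that $\tau\le C\omega_j$, and $\sum_j\omega_j\le C$ because the arcs overlap boundedly. Hence the sum of $\tau^2$ over all $(j,\tau)$ with $y\in A'_{j,\tau}$ is at most $C\beta$. Summing \eqref{quad} finishes the proof.
\end{proof}

\begin{corollary}\label{pins}
There is an absolute constant $L_1$ such that $\mu_N(A)\le L_1\mu_N(A^{E,L_1})$ whenever $E$ has at most two points and $E\subset X_x$ for all $x\in A$.
\end{corollary}

To see this, treat the points one at a time. Keep the jets that already have a suitable extension, using Lemma~\ref{l1}(a), and apply Lemma~\ref{l4} to the others.

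We also need two facts about arbitrary plane sets. Let $B=B(0,\sqrt3)$, and let $\Delta=B(u_0,r)\subset B$ be disjoint from $-\Delta$. Take a smooth real function $\chi$ that vanishes near $-u_0$ and equals 1 outside $B(-u_0,r/2)$. For $|u_*|\ge10$ and $t\in\CC^m$, put
\[
H_t(u)=u+\chi(u)v_t(u),\qquad v_t(u)=\Big(1-\frac u{u_*}\Big)\sum_{k=1}^m\frac{t_k}{(u+u_0)^k}.
\]
For small $t$, this is a diffeomorphism of $\CC$ that fixes $u_*$ and is conformal outside $-\Delta$.

\begin{lemma}\label{l5}
There are $t_0,C$, depending only on $\Delta,\chi,m$, such that the following holds. For every measurable $W\subset\CC$ and $\eta>0$, the set of $t$ with $|t|\le t_0$ for which $W_t=H_t^{-1}(W)$ satisfies
\begin{equation}\label{fold}
\Delta\subset W_t,\qquad W_t\cap(-W_t)=\emptyset,\qquad |B\setminus(W_t\cup(-W_t))|\le\eta
\end{equation}
has measure at most $C\eta^m$.
\end{lemma}

\begin{proof}
Allow $u_*=\infty$, so that $u_*$ ranges over a compact set. Give the unit ball of real $L^\infty(\CC)$ its weak$^*$ topology. Let $\mathcal K$ be the compact set of those $\varrho$ in it that are odd on $B$ and equal 1 on $\Delta$.

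For $\varrho\in\mathcal K$, the distribution $\nabla\varrho$ on $B$ is even and vanishes on $\pm\Delta$. So for an even real $\psi\in C_c^\infty(B)$, the differential of $t\mapsto\int(\varrho\circ H_t)\psi$ at $0$ is
\[
t\mapsto\tfrac12\langle \tilde v_t\cdot\nabla\varrho,\psi\rangle,\qquad \tilde v_t(u)=v_t(u)+v_t(-u).
\]
Suppose that this vanishes for all such $\psi$ both at $t\ne0$ and at $it$. Then $\nabla\varrho=0$ away from the zeros of the nonzero rational function $\tilde v_t$. So $\varrho$ is constant on $B$, which is impossible. The common kernel therefore has real dimension at most $m$. We can choose even $\psi_1,\ldots,\psi_m$ so that
\[
\Phi_\varrho(t)=\Big(\int(\varrho\circ H_t)\psi_i\Big)_{i=1}^m
\]
has rank $m$ at $0$.

A change of variables shows that the derivatives of $\Phi_\varrho$ are jointly continuous in $(\varrho,u_*,t)$. By compactness there are a neighbourhood $\mathcal N$ of $\mathcal K$, a number $t_0$, and finitely many families $(\psi_i)$ with this property: for each $\varrho\in\mathcal N$ and each $u_*$, one of the families satisfies
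\[
|\{|t|\le t_0:|\Phi_\varrho(t)|\le s\}|\le Cs^m\quad\text{for all }s>0.
\]

Take $\varrho=2\cdot1_W-1$. Any limit of such functions satisfying \eqref{fold} with $t\to0$ and $\eta\to0$ lies in $\mathcal K$. So, after decreasing $t_0$, we may assume $\varrho\in\mathcal N$ when $\eta$ is small; for other $\eta$ there is nothing to prove. Finally, \eqref{fold} gives
\[
\int(\varrho\circ H_t)\psi_i=\int(1_{W_t}+1_{-W_t}-1)\psi_i=O(\eta).\qedhere
\]
\end{proof}

For $|\zeta_*|\ge10$ and $t\in\CC^2$, put
\[
k_t(\zeta)=\zeta+(t_1\zeta^{-4}+t_2\zeta^{-5})(1-\zeta/\zeta_*).
\]

\begin{lemma}\label{l6}
There are absolute constants $t_0,C$ such that the following holds. For any $W\subset\CC$, $|\zeta_0|=1$ and $\omega>0$, the set of $t$ with $|t|\le t_0$ for which
\[
W\subset k_t(\{|\zeta|>1\}),\qquad\dist(k_t(\zeta_0),W)\le\omega
\]
has measure at most $C\omega^{3/2}$.
\end{lemma}

\begin{proof}
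We may assume that $\omega$ is small. The curve $k_t(\partial\DD)$ is $C^2$-close to the circle. Let $\mathbf n$ be its outer unit normal at $P=k_t(\zeta_0)$. Then $W$ misses $B(P-\frac34\mathbf n,\frac34)$. Put $Z=P-\frac12\mathbf n$. The affine map $t\mapsto(k_t(\zeta_0),k_t'(\zeta_0))$ is uniformly nondegenerate, so the pair $(Z,\mathbf n)$ has bounded density.

We have $\frac12\le\dist(Z,W)\le\frac12+\omega$. Let $P_Z$ be a point of $\overline W$ nearest to $Z$. From $|P_Z-Z+\frac14\mathbf n|\ge\frac34$ we get $\langle P_Z-Z,\mathbf n\rangle\ge\frac12-C\omega$. So, given $Z$, the vector $\mathbf n$ lies in an arc of length $C\sqrt\omega$.

It remains to show that the possible $Z$ have area at most $C\omega$. Since $\langle Z-Z',P_Z-P_{Z'}\rangle\ge0$, the map $Z\mapsto P_Z+\lambda(Z-P_Z)$ multiplies distances by at least $\lambda$ when $\frac12\le\lambda\le1$. It multiplies the distance to $W$ by exactly $\lambda$. Hence $c/\omega$ values of $\lambda$ give disjoint images in a bounded set, and the bound follows.
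\end{proof}

\section{The main result}

We return to Problem~\ref{p1}. We first show that a typical image has neither narrow cracks nor narrow necks. Fix
\[
\theta=1/40,\qquad M=2L_0+L_1+1,\qquad F_x(z)=f_x(e^{-M/N}z).
\]
A \emph{contact} of $x$ is a pair $(p,s)$ such that $p\in X_x$ lies on the boundary of an open disc of radius $s$ disjoint from $X_x$. Call $x\in\JJ_R$ \emph{$\kappa$-thick} if
\begin{equation}\label{thick}
|X_x\cap B(p,s)|\ge\kappa s^{2+\theta}
\end{equation}
for all contacts with $|p|\le R$ and $s\le1$. From now on, constants may depend on $R$.

\begin{lemma}\label{l7}
The $\mu_N$-measure of the jets in $\JJ_R$ that are not $\kappa$-thick tends to $0$ with $\kappa$, uniformly in $N$.
\end{lemma}

\begin{proof}
Write $X=X_x$. We first check that for $L\ge1$ and $p\in X$,
\begin{equation}\label{levels}
|\{G_x\le L\}\cap B(p,s)|\le C_L|X\cap B(p,C_Ls)|.
\end{equation}
For $q=f_x(z)\in B(p,s)$ with $1<G_x(q)\le L$, put $\ell(q)=|f_x'(z)|/N$. By distortion, $B(q,C_L\ell(q))$ contains a disc of radius $c_L\ell(q)$ lying in $X$, centered at $f_x(e^{-1/(2N)}z/|z|)$. If $\ell(q)\le100s$ for all such $q$, the Vitali covering lemma gives \eqref{levels}. Otherwise $f_x^{-1}$ is univalent in $B(p,10s)$. Since $f_x^{-1}(p)$ lies outside the disc $e^{-1/N}\DD$, distortion then gives $|X\cap B(p,s)|\ge cs^2$, and \eqref{levels} holds again.

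It suffices to consider \eqref{thick} for dyadic $s\le s_0=10^{-4}/R$. Put $L=2L_0+L_1$, and let $Q\ge4C_{9L}$ be a power of two. Suppose that \eqref{thick} fails at such a contact. It holds at the same $p$ for very small $s$, because $\partial X$ is an analytic curve. So there is a contact $(p,s)$, with $s\le s_0$ dyadic, such that \eqref{thick} holds for $s$ and fails for $Qs$.

By \eqref{levels}, every $w\in X\cap B(p,s)$ then satisfies
\begin{equation}\label{small}
|\{G_x\le9L\}\cap B(w,3s)|\le C\kappa s^{2+\theta}.
\end{equation}
Let $B(p',s)\subset B(w,3s)$ be the disc of the contact. For small $\kappa$, the disc $B(p',s/2)$ contains a point where $G_x>9L$. By Harnack's inequality, $G_x>L$ throughout $B(p',s/2)$.

Let $A(w,s)$ be the set of $x\in\JJ_R$ for which $w\in X_x$, \eqref{small} holds, and $\{G_x>L\}\cap B(w,3s)$ contains a disc of radius $s/2$. By Fubini's theorem, the exceptional jets have measure at most
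\begin{equation}\label{sum}
\sum_s\frac1{\kappa s^{2+\theta}}\int_{|w|\le R+1}\mu_N(A(w,s))\,d^2w.
\end{equation}

Fix $w$ and $s$. By Koebe's theorem we may assume $|w|\ge1/(8R)$. By Corollary~\ref{pins} it suffices to estimate the measure of $Y=A(w,s)^{\{w\},L_1}$. Let $\Sigma(u)=\sqrt{(u-w)/s}$, with a fixed value $u_*=\Sigma(0)$. If $g$ is an extension from the definition of $Y$, then $\Sigma\circ g$ is univalent, and its image is disjoint from its negative. The set $\Sigma(\{G_g>2L_0\})$ contains a disc $\Delta\subset B$ from a fixed finite list. We split $Y$ accordingly and fix $\Delta$.

For $|t|\le t_0$, the germ $H_t\circ\Sigma-u_*$ carries the jet of $g$ to a jet $y$ with extension $H_t\circ\Sigma\circ g-u_*$. The ratio $|y_1/\Sigma'(0)|$ is bounded above and below, so all these $y$ lie in a set of measure at most $C$. By \eqref{core} and \eqref{small}, the set $W=u_*+W_y$ satisfies \eqref{fold} with $\eta=C(\kappa s^\theta)^{1/2}$. This set depends only on $y$. Integrating \eqref{haar} over $t$ and applying Lemma~\ref{l5} for each $y$, we get
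\[
\mu_N(Y)\le C_m(\kappa s^\theta)^{m/2}.
\]
With $m=200$, the sum \eqref{sum} is $O(\kappa)$.
\end{proof}

Let $\BB$ be the set of jets that have an extension with values in $\DD$.

\begin{lemma}\label{l8}
For every $R$ and $\delta>0$ there is a compact set $\mathcal C\subset C(\overline\DD)$, contained in $\{\|F\|<1\}$, such that for all large $N$,
\[
\mu_N\{x\in\BB\cap\JJ_R:F_x\notin\mathcal C\}\le\delta.
\]
\end{lemma}

\begin{proof}
By \eqref{core}, $\|F_x\|\le1$ on $\BB$. By homogeneity, the jets with $t<\|F_x\|\le1$ have measure $\log(1/t)$. So only compactness is at issue. By Lemma~\ref{l7} we may consider only $\kappa$-thick jets, and constants may now depend on $\kappa$.

Put $f=f_x(e^{-1/N}\cdot)$ and $d(w)=\dist(w,X_x)$. An \emph{$\eps$-neck} is a pair of points $q=f(r\zeta)$ and $b=f(r'\zeta)$, with $|\zeta|=1$ and $0<r<r'<1$, such that
\[
G_x(b)\ge M,\quad d(q)=\eps,\quad |b-q|=\eps^\theta,\quad d\ge\eps/2\text{ on }\Gamma=f([0,r'\zeta]).
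\]
Let $A_\eps$ be the set of $\kappa$-thick jets in $\BB\cap\JJ_R$ that have an $\eps$-neck. We will prove that for small $\eps$,
\begin{equation}\label{neck}
\mu_N(A_\eps)\le C\eps^{1/8}.
\end{equation}

This suffices. Indeed, outside a set of small measure there are then no $\eps$-necks with dyadic $\eps\le\eps_0$. Follow the image of a radius under $F_x$. Between the first points where $d=\eps$ and $d=\eps/2$, it moves by at most $\eps^\theta$. So after the first of these points it moves by at most $C\eps^\theta$ in total. The part before that point has hyperbolic length at most $C\eps^{-2}$ in $f(\DD)$, as one sees by packing discs of radius $\eps/2$ into $B(0,2)$. Therefore $\|F_x-F_x(r_\eps\cdot)\|\le C\eps^\theta$ for some $r_\eps<1$ and all $N\ge N(\eps)$. Each single $N$ contributes a precompact family, so the whole family is precompact.

\medskip\noindent
\emph{Step 1. Points on the two sides of a neck.}
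The growth theorem gives $\eps^\theta\le C\eps\big(\frac{1-r}{1-r'}\big)^2$, and $1-r'\ge c/N$. So $N(1-r)\ge c\eps^{-(1-\theta)/2}$. By distortion,
\begin{equation}\label{deep}
G_x\ge\eps^{-1/3}\quad\text{within distance $\eps/4$ of }f([0,r\zeta]).
\end{equation}

Both $0$ and $r'\zeta$ are at a large hyperbolic distance from $r\zeta$. Take either half-circle with ends $\pm\zeta$. With probability at least $1/4$, Brownian motion from $r\zeta$ exits $\DD$ through it without meeting $(-\zeta,0]\cup[r'\zeta,\zeta)$. By the Beurling estimate, its image stays in $B(q,C_0\eps)$ with probability at least $7/8$, for an absolute $C_0\ge1$. Hence there is a curve in $B(q,C_0\eps)$ that joins two points $p_1,p_2\in X_x$ and crosses $\Gamma$ an odd number of times.

The function $\Xi(w)=\exp\big(\frac12\int_\Gamma\frac{du}{u-w}\big)$ is a branch of $\sqrt{(w-b)/w}$ off $\Gamma$. In $B(q,2C_0\eps)$ it equals $\pm\Xi_0$, where $\Xi_0$ is a holomorphic branch, and the sign changes exactly across $\Gamma$. The sign splits $X_x\cap B(q,2C_0\eps)$ into sets $X_+$ and $X_-$, each containing one of $p_1,p_2$. A segment joining them meets $\Gamma$, so $\dist(X_+,X_-)\ge\eps$.

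Some point of $[p_1,p_2]$ is at distance exactly $\eps/4$ from $X_+$. It gives a contact $(p,\eps/4)$ with $p\in X_+$. The same holds for $X_-$. By \eqref{thick}, $|X_\pm|\ge c\eps^{2+\theta}$. Consequently
\begin{equation}\label{fub}
\mu_N(A_\eps)\le C\eps^{-4-2\theta}\iint\mu_N(A(w_1,w_2))\,d^2w_1\,d^2w_2,
\end{equation}
where $A(w_1,w_2)$ consists of the $x\in A_\eps$ having a neck with $w_1\in X_+$ and $w_2\in X_-$. Here $\eps\le|w_1-w_2|\le C\eps$ and $c\le|w_i|\le3/2$.

\medskip\noindent
\emph{Step 2. A square root.}
Fix $w_1,w_2$. Put $l=(w_1-w_2)/4$, and let $a$ be the root of $a+l^2/a=(w_1+w_2)/2$ close to $w_1$. Set
\[
J(u)=u+\frac{l^2}{u-a}+\frac{l^2}a,\qquad\sigma(u)=a+\frac{l^2}{u-a}.
\]
Then $J(0)=0$, $J\circ\sigma=J$, and the critical values of $J$ are $w_1,w_2$.

Let $x\in A(w_1,w_2)$, and let $g\sim_{L_1}f_x$ omit $w_1,w_2$. Then $g=J\circ\varphi$ with $\varphi\in\UU$, and $\Gamma\subset\{G_g>2L_0\}$. Continuation along $\Gamma$ multiplies $\sqrt{(w-w_1)/(w-w_2)}$ by $\Xi(w_1)/\Xi(w_2)$, which is close to $-1$. So the lift of $\Gamma$ starts on the branch of $J^{-1}$ close to the identity and ends on the other branch. Using also \eqref{deep}, we obtain:
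\begin{enumerate}
\item[(i)] $\varphi(\DD)$ omits $a$ and is disjoint from $\sigma(\varphi(\DD))$;
\item[(ii)] $G_\varphi\ge\eps^{-1/4}$ within distance $\eps/10$ of a curve in $B(0,2)$ joining $0$ to $B(a,C\eps)$;
\item[(iii)] $G_\varphi(\sigma(b))>2L_0$ for some $b$ with $|b|\le2$ and $|b-a|\ge\eps^\theta/2$.
\end{enumerate}
Let $Y$ be the set of jets in $\JJ_{2R}$ having an extension with these properties. By Corollary~\ref{pins} and \eqref{haar}, $\mu_N(A(w_1,w_2))\le C\mu_N(Y)$.

\medskip\noindent
\emph{Step 3. A discrete picture of the image.}
Put $\rho=\exp(-\eps^{-1/5}/N)$. For $\varphi\in\UU$ define
\[
r_\varphi(\varphi(z))=(\rho-|z|)|\varphi'(z)|\quad(|z|\le\rho),\qquad r_\varphi=0\text{ elsewhere}.
\]
This function is $7$-Lipschitz. On $\varphi(\rho\DD)$ it lies between $1/2$ and $4$ times the distance to the boundary of that domain. Write $r_y=r_{f_y}$. If $\varphi$ extends $y\in\JJ_{4R}$, then \eqref{fine} gives
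\begin{equation}\label{rr}
|r_\varphi-r_y|\le C\rho^N\le\eps^5\quad\text{on }B(0,4).
\end{equation}

Let $h=10^{-4}\eps$ and $\lambda\in[100h,200h]$. Call a site $p\in h\mathbb Z^2\cap B(0,3)$ \emph{open} if $r_y(p)>\lambda$. Let $O_y$ be the union of the discs $\overline B(p,h)$ over the nearest-neighbour cluster of open sites containing $0$. This definition does not involve $w_1,w_2$. For $y\in Y$, property (ii) shows that $O_y$ is a continuum containing $0$, with $\dist(a,O_y)\le C\eps$. Moreover, $B(p,20h)\subset\varphi(\DD)$ for every site $p$ of the cluster.

Let $Y_\lambda$ consist of the $y\in Y$ such that
\begin{equation}\label{stable}
|r_y(p)-\lambda|>\eps^4+c_1\eps\,(\eps/|p-a|)^3
\end{equation}
for all sites with $|p-a|\ge h$. If $c_1$ is a small absolute constant, the right sides sum to at most $25h$. Then each $y\in Y$ belongs to $Y_\lambda$ for at least half of the values of $\lambda$. So $\mu_N(Y)$ is at most twice the mean of $\mu_N(Y_\lambda)$ over $\lambda$.

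\medskip\noindent
\emph{Step 4. Deformations that preserve the picture.}
Fix $\lambda$ and one of the finitely many values $O$ of $O_y$ on $Y_\lambda$. Use the coordinate $U=(u-a)/\eps$. The continuum $\sigma(O)$ lies in $|U|\le C$ and contains a disc $|U-U_0|\le c$. Let $\Psi$ map $|\zeta|>1$ conformally onto the unbounded component $D$ of its complement, with $\Psi(\infty)=\infty$. Let $\zeta_*$ correspond to $u=0$. By (i), $\varphi(\DD)\subset D$.

Let $\tau>0$ be a small constant. There is a unique function
\[
Q(U)=\alpha_1U+\alpha_0+\frac{\alpha_{-1}}{U-U_0}+\frac{\alpha_{-2}}{(U-U_0)^2}
\]
such that $Q(\Psi((1+\tau)\Psi^{-1}(U)))=U+O(U^{-3})$ at infinity. Its coefficients differ from those of the identity by $O(\tau)$, so $Q$ is univalent in $D$. For $|t|\le\tau/100$ put
\[
\Theta(\zeta)=Q(\Psi((1+\tau)\zeta))+\mathrm{const},\qquad g_t=\Theta\circ k_t\circ\Psi^{-1},
\]
where the constant is chosen so that $\Theta(\zeta_*)=\Psi(\zeta_*)$. This constant is $O(\tau\eps^3)$. The map $\Theta$ is univalent in $|\zeta|>1/(1+\tau)$ and does not depend on $t$. The map $g_t$ is univalent in $D$ and fixes $u=0$.

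On the discs $B(p,10h)$, with $p$ in the cluster, we have $|U|\ge c$ and $|\Psi^{-1}|\ge1+c$. The second bound is Harnack's inequality for $\log|\Psi^{-1}|$ along the cluster, which has boundedly many sites in any region $|U|\le C$. Hence $g_t(U)-U=O(\tau)$ on these discs for bounded $U$. The Schwarz lemma at infinity handles the remaining $U$, which satisfy $|U|\le C/\eps$. In the original coordinate, we get on these discs
\[
|g_t(u)-u|\le C\tau\eps\,(\eps/|u-a|)^3.
\]

Let $p$ be in the cluster or adjacent to it, and put $\eta=(\eps/|p-a|)^3$. By Rouch\'e's theorem and Cauchy's estimate, $p=g_t(p')$ with $|p'-p|\le C\tau\eps\eta$ and $|g_t'(p')-1|\le C\tau\eta$. Also
\[
r_{g_t\circ\varphi}(p)=|g_t'(p')|\,r_\varphi(p').
\]
Fix $\tau$ small enough compared with $c_1$. By \eqref{rr} and \eqref{stable}, $p$ is then open for $g_t\circ y$ exactly when it is open for $y$. Thus
\begin{equation}\label{same}
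O_{g_t\circ y}=O\qquad\text{for all }y\in Y_\lambda\text{ with }O_y=O.
\end{equation}

\medskip\noindent
\emph{Step 5. Counting.}
For $y'\in\JJ_{4R}$ with $O_{y'}=O$, let $T(y')$ be the set of $t$ such that $y'=g_t\circ y$ for some $y\in Y_\lambda$ with $O_y=O$. Let $T(y')$ be empty if $O_{y'}$ is not one of these values $O$. Integrate \eqref{haar} over $t$ and sum over $O$. By \eqref{same},
\begin{equation}\label{count}
\mu_N(Y_\lambda)\le C\int_{\JJ_{4R}}|T(y')|\,d\mu_N(y').
\end{equation}

Put $W=\Theta^{-1}(W_{y'})$. By \eqref{core}, for $t\in T(y')$ the set $W$ lies in $k_t(\{|\zeta|>1\})$ and contains $k_t(\Psi^{-1}(\sigma(b)))$ for some $b$ as in (iii).

Let $d_O$ be the distance to $O$, and let $\gr$ be the Green function of the complement of $O$ in the sphere. Then $\gr(b,a)=\log|\Psi^{-1}(\sigma(b))|$. By (i), $b\notin\varphi(\DD)$, so $d_O(b)\ge h$. In the coordinate $U$, the point $\sigma(b)$ is within $C\eps^{1-\theta}$ of $\sigma(0)\in\sigma(O)$. The standard bound $\dist(\Psi(\zeta),\partial D)\ge c(|\zeta|-1)^2/|\zeta|$ therefore gives
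\[
\gr(b,a)\le C\eps^{(1-\theta)/2}.
\]

Cover the possible points $b$ by discs $B(b_i,d_O(b_i)/4)$ centered at such points, with the discs $B(b_i,d_O(b_i)/20)$ disjoint. By Harnack's inequality and the gradient estimate, on each covering disc $\Psi^{-1}\circ\sigma$ stays within $C\gr(b_i,a)$ of one point of the circle. Put $s=\eps^\theta/4$. Lemma~\ref{l6} gives
\begin{equation}\label{T}
|T(y')|\le C\sum_i\gr(b_i,a)^{3/2}\le C\eps^{(1-\theta)/4}\int\frac{\gr(b,a)}{d_O(b)^2}\,d^2b,
\end{equation}
where the integral is over $|b-a|\ge s$, $h/2\le d_O(b)\le3$.

The diameter of $O$ is at least $c$. So Brownian motion started within distance $v\le6$ of $O$ hits $O$ by time $v^2$ with probability at least $c$. Since $\gr/\pi$ is the occupation density, the Markov property gives
\begin{equation}\label{occ}
\int_{d_O(b)\le v}\gr(b,u)\,d^2b\le Cv^2\quad\text{for all }u.
\end{equation}
Let $P_O(a)$ be the probability that Brownian motion from $a$ leaves $B(a,s)$ before hitting $O$. Apply \eqref{occ} from the exit point and sum over $v=h,2h,4h,\ldots$. This bounds the integral in \eqref{T} by $CP_O(a)\log(1/\eps)$.

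By optional stopping, $s^2P_O(a)\le C\int_{B(a,s)}\gr(b,a)\,d^2b$. Using \eqref{occ} in the variable $a$, we get
\[
\int_{d_O(a)\le C\eps}P_O(a)\,d^2a\le C\eps^{2-2\theta}.
\]
Finally, integrate \eqref{count} over $(w_1,w_2)$, using the variables $(a,l)$ and the fact that $O_{y'}$ does not depend on them. The variable $l$ ranges over an area $C\eps^2$. Averaging over $\lambda$ and substituting in \eqref{fub}, we obtain
\[
\mu_N(A_\eps)\le C\eps^{-4-2\theta}\,\eps^2\,\eps^{2-2\theta}\,\eps^{(1-\theta)/4}\log\frac1\eps
=C\eps^{23/160}\log\frac1\eps.
\]
This proves \eqref{neck}.
\end{proof}

\subsection{Remarks}
The last two proofs share one plan. An unwanted image is opened by Koebe's square root transformation and then deformed in many ways. Each deformation preserves volume, while a given result can come from only a few of them. This is a continuous form of the multi-valued map principle used for self-avoiding walks; see, for example, \cite{DH}. In Lemma~\ref{l8} the harmonic measures of the possible positions of a neck have an almost bounded sum, so what matters is that the exponent $3/2$ exceeds 1.

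\medskip

The \emph{hull} $\widehat K$ of a compact set $K\subset\CC$ is the complement of the unbounded component of $\CC\setminus K$. Consider a planar Brownian bridge from $0$ to $0$ of duration 1. Its hull is almost surely a closed Jordan region \cite{BL} with $0$ in its interior. Let $\mathbf F$ map $\DD$ conformally onto this interior, with $\mathbf F(0)=0$ and $\mathbf F'(0)>0$. Put
\[
\ff(z)=\mathbf F(z)/\mathbf F'(0)=z+A_2z^2+A_3z^3+\ldots.
\]

\begin{theorem}\label{main}
Let $x$ be uniformly distributed in $V_N$, and let $L>0$. For any Borel choice of extensions, $f_x(e^{-L/N}z)$ converges in distribution to $\ff(z)$ in the space $C(\overline\DD)$ as $N\to\infty$. In particular, $(a_2,\ldots,a_m)$ converges in distribution to $(A_2,\ldots,A_m)$ for every $m$.
\end{theorem}

\begin{proof}
By Lemma~\ref{l2} it suffices to treat $F_x$. Write $K(F)=F(\overline\DD)$, with hull $\widehat K(F)$. For a finite set $E\not\ni0$ of at least two points, let $\pi_E:\DD\to\CC\setminus E$ be the universal covering with $\pi_E(0)=0$ and $\pi_E'(0)>0$. Every $g\in\UU$ omitting $E$ equals $\pi_E\circ\varphi$ with $\varphi\in\UU$ mapping into $\DD$. So in the setting of Corollary~\ref{pins}, with two points,
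\begin{equation}\label{lift}
\mu_N(A)\le L_1\mu_N(A^*),\qquad A^*=\pi_E^{-1}\circ A^{E,L_1}\subset\BB.
\end{equation}

\medskip\noindent
\emph{Step 1. Tightness.}
Let $x\in\JJ_R$ be $\kappa$-thick. The point of $X_x$ nearest to $0$ gives a contact. Hence the pairs $E=\{w_1,w_2\}\subset X_x$ with
\[
1/(8R)\le|w_i|\le2R,\qquad |w_1-w_2|\ge c_\kappa
\]
have measure at least $c_\kappa$. The coverings $\pi_E$ for pairs obeying these bounds form a compact family. The sets $A^*$ with $A\subset\JJ_R$ all lie in one $\JJ_{R'}$.

Take $\mathcal C$ from Lemma~\ref{l8} for $R'$ and $\delta$. The functions $\pi_E\circ F$ with $F\in\mathcal C$ form a compact set $\mathcal C'$. Fix $\eps>0$, and apply \eqref{lift} to the $\kappa$-thick jets with $E\subset X_x$ and $\dist(F_x,\mathcal C')>\eps$. By Lemma~\ref{l2} and compactness, no $y\in A^*$ has $F_y\in\mathcal C$ once $N$ is large, uniformly in $E$. Integration over $E$ gives
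\[
\limsup_{N\to\infty}\mu_N\{x\in\JJ_R\text{ $\kappa$-thick}:\dist(F_x,\mathcal C')>\eps\}\le C_\kappa\delta.
\]
Together with Lemma~\ref{l7}, this proves tightness.

Pass to a subsequence along which the law of $F_x$, $x\in V_N$, converges to a probability measure $\nu$ on $S\cap C(\overline\DD)$. The image of $\mu_N$ under $x\mapsto F_x$ then converges to the image $\mu$ of $\frac{d^2\alpha}{2\pi|\alpha|^2}\times\nu$ under $(\alpha,F)\mapsto\alpha F$. Here and below, convergence is weak convergence of the restrictions to each $\JJ_R$. Along a further subsequence, the image of $\mu_N|_{\BB}$ converges to a measure $\mu^0\le\mu$ carried by $\{\|F\|<1\}$.

\medskip\noindent
\emph{Step 2. Conformal invariance.}
For every finite $E$ and $\delta>0$,
\begin{multline}\label{omit}
\mu_N\{x\in\JJ_R:\dist(K(F_x),E)\ge\delta,\\ x\text{ has no extension omitting }E\}\to0.
\end{multline}
Indeed, by tightness we may confine $F_x$ to a compact set. By Lemma~\ref{l2}, all extensions then satisfy $G_f\le\beta_N$ on $E$, where $\beta_N\to0$. Order the points of $E$, and consider the first one that cannot be omitted together with its predecessors. Lemma~\ref{l4} bounds each of the resulting sets by $C\beta_N\mu_N(\JJ_{2R})$.

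Let $D\ni0$ be a bounded simply connected domain. Let $\Phi$ be its Riemann map, with $\Phi(0)=0$ and $\Phi'(0)=r(D)>0$. Every jet in $\Phi\circ\BB$ has an extension. So \eqref{haar} and Lemma~\ref{l2} give $\Phi_*\mu^0\le\mu|_{\{K\subset D\}}$, where $\Phi$ acts by composition.

Conversely, let $E\subset\CC\setminus D$ be finite. The jets having an extension omitting $E$ lie in $\pi_E\circ\BB$. So \eqref{omit} gives $\mu|_{\{K\subset D\}}\le(\pi_E)_*\mu^0$. With the branch of $\pi_E^{-1}$ on $D$ that fixes $0$, this implies
\[
(\pi_E^{-1})_*\big(\mu|_{\{K\subset D\}}\big)\le\mu^0.
\]
Let $E$ increase to a dense subset of $\CC\setminus D$. By the theorems of Montel and Hurwitz, the $\pi_E$ have limits, and each limit maps into $D$ with derivative at least $r(D)$ at $0$. By the Schwarz lemma, $\pi_E\to\Phi$. Hence $\pi_E^{-1}\to\Phi^{-1}$ locally uniformly in $D$, and we conclude that
\begin{equation}\label{restr}
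\mu|_{\{K\subset D\}}=\Phi_*\mu^0,\qquad\text{in particular}\qquad\mu^0=\mu|_{\{\|F\|<1\}}.
\end{equation}

\medskip\noindent
\emph{Step 3. The law of the hull.}
This step follows Werner's uniqueness argument \cite[Section 3]{W}. By \eqref{restr},
\[
\mu\{K\subset D,\ |F'(0)|>\eps\}=\int_{\eps/r(D)}^\infty\nu\{\|F\|<1/t\}\frac{dt}t.
\]
Subtracting two such identities and letting $\eps\to0$, we get for $D'\subset D$
\begin{equation}\label{log}
\mu\{K\subset D,\ K\not\subset D'\}=\log\frac{r(D)}{r(D')}.
\end{equation}

Let $\mathbb P^t$ be the law of the Brownian bridge from $0$ to $0$ of duration $t$, and put $\mu^{\mathrm{br}}=\int_0^\infty\mathbb P^t\frac{dt}{2t}$. In terms of Dirichlet heat kernels, its mass on the event in \eqref{log} is
\[
\pi\int_0^\infty\big(p^D_t(0,0)-p_t^{D'}(0,0)\big)\,dt.
\]
This is the difference of the two Green functions at their pole, which is again $\log(r(D)/r(D'))$.

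The events $\{K\subset D\}$ depend only on the hull and are closed under intersection. Countably many of them separate the hulls of continua containing $0$, so they generate the Borel sets of such hulls. Apply the uniqueness theorem for measures on each of the sets $\{K\subset R\DD,\ K\not\subset\eps\DD\}$, which have finite mass. It follows that the hull has the same distribution under $\mu$ and $\mu^{\mathrm{br}}$.

\medskip\noindent
\emph{Step 4. The image fills its hull.}
Fix $E=\{w_1,w_2\}$. We first claim that for $\mu^0$-almost every $F$,
\begin{equation}\label{claim}
\pi_E\circ F\text{ univalent}\quad\Longrightarrow\quad w_1\notin\widehat K(\pi_E\circ F).
\end{equation}

By Step 3, $H=\widehat K(F)$ is a closed Jordan region, and $\partial H\subset\overline{F(\DD)}$. Let $T$ be a nontrivial covering transformation. The open connected set $TF(\DD)$ misses $F(\DD)$, hence misses $\partial H$. It cannot lie in $H$, for then $TH\subset H$ and $T$ would have a fixed point. So it misses $H$. The interior of $H$ therefore misses $\partial(TH)$. It contains $0$, which is not in $TH$ by the same argument for $T^{-1}$. Thus
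\begin{equation}\label{int}
TH\cap\operatorname{int}H=\emptyset\quad\text{for all }T\ne\mathrm{id}.
\end{equation}

For the hull of almost every Brownian loop $\ell$ in $\DD$, property \eqref{int} forces $TH\cap H=\emptyset$ for all $T\ne\mathrm{id}$. Otherwise the boundaries meet. Then $\ell(s)=T\ell(s')$ for some $T\neq\mathrm{id}$ and $s'<s$. The time $s$ is not the final time, because $\ell$ almost surely avoids the points $T^{-1}(0)$. Take a rational $u\in(s',s)$. The first time after $u$ at which $\ell$ hits $T\ell([0,u])$ is a stopping time. Immediately afterwards, $\ell$ almost surely makes a closed loop around its position. That point of $TH$ is then interior to $H$, contrary to \eqref{int}.

So $\pi_E$ is injective on $H$. Then $\pi_E(H)$ is a closed Jordan region that contains $K(\pi_E\circ F)$ and misses $E$. This proves \eqref{claim}.

By Skorokhod's theorem, we can choose random jets $\xi_N$, distributed by the normalized restriction of $\mu_N$ to $\JJ_2$, so that $F_{\xi_N}\to F$ almost surely. Take $\eps_N\to0$ with $\mathbb P\{\|F_{\xi_N}-F\|>\eps_N\}\to0$. The set $\mathcal Z$ of functions whose hull contains $w_1$ is closed. Apply \eqref{lift} to
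\[
A_N=\{x\in\JJ_2:E\subset X_x,\ \dist(F_x,\mathcal Z)\le\eps_N\}.
\]
By Lemma~\ref{l2}, any subsequential limit of functions $F_y$, $y\in A_N^*$, either has norm 1 or violates \eqref{claim}. These limits form a $\mu^0$-null set. So $\mu_N(A_N^*)\to0$, and
\[
\mathbb P\{w_1,w_2\in X_{\xi_N}\cap\widehat K(F)\}\to0.
\]
Integrating over bounded sets of $(w_1,w_2)$, we find that
\begin{equation}\label{area}
|X_{\xi_N}\cap\widehat K(F)|\to0\quad\text{in probability}.
\end{equation}

Suppose that $F(\DD)\ne\operatorname{int}\widehat K(F)$ with positive probability. On this event the interior, being connected, contains a boundary point of $F(\DD)$. So there is $q\in F(\DD)$ with $s=\dist(q,\partial F(\DD))<1$ and $B(q,3s)\subset\widehat K(F)$. By the Carath\'eodory kernel theorem, $s_N=\dist(q,X_{\xi_N})\to s$. This gives contacts $(p_N,s_N)$ with $B(p_N,s_N)\subset\widehat K(F)$ for large $N$. Lemma~\ref{l7}, with $R$ large and $\kappa$ small, now contradicts \eqref{area}.

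Hence $\nu$-almost every $F$ is the Riemann map onto the interior of its hull. The measure $\nu$ is invariant under the rotations $e^{-i\alpha}F(e^{i\alpha}z)$, because $V_N$ is. Restrict the identity of Step 3 to hulls with conformal radius in $[1,e]$, and rescale them to conformal radius 1. By Brownian scaling, we find that $\nu$ is the law of $\ff$. The subsequence was arbitrary, so the proof is complete.
\end{proof}

\section{The limit theorem and coverings}

For $x\in V_N$, let $\mathcal K(x)$ be the \emph{Koebe set} of $x$, that is, the intersection of the images of all its extensions. Let $R(x)$ be the radius of the largest disc about $0$ inside $\mathcal K(x)$. Koebe's theorem says that $R(x)\ge1/4$. The next result answers the second part of Problem~\ref{p1}.

\begin{theorem}
Uniform points $\xi_N\in V_N$ can be coupled with $\ff$ so that
\[
R(\xi_N)\to\min_{|z|=1}|\ff(z)|\quad\text{almost surely},
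\]
and so that, in every bounded region, the area of the symmetric difference of $\mathcal K(\xi_N)$ and $\ff(\DD)$ tends to $0$ in probability.
\end{theorem}

\begin{proof}
Choose the coupling so that $F_{\xi_N}\to\ff$ almost surely. By \eqref{core}, $F_x(\DD)\subset\mathcal K(x)\subset f_x(\DD)$. Both $F_{\xi_N}$ and $f_{\xi_N}$ tend to $\ff$ locally uniformly. The kernel theorem gives the first claim, and shows that $\mathcal K(\xi_N)$ eventually contains each compact subset of $\ff(\DD)$.

The jet $\alpha x$ has no extension omitting 1 exactly when $1/\alpha\in\mathcal K(x)$. So \eqref{omit} with $E=\{1\}$ shows that the area of $\mathcal K(\xi_N)\setminus\ff(\overline\DD)$ in a bounded region tends to $0$ in probability. Finally, $\ff(\partial\DD)$ has area zero, since it lies on a rescaled Brownian path.
\end{proof}

The same limit can be read off from polynomials. We use the classical observation, due to Szeg\H{o} and Levin, that sections of a univalent function are univalent in a smaller disc.

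\begin{corollary}
Put $r=N^{-10/N}$. For large $N$ and every $x\in V_N$, the polynomial
\[
P_x(z)=z+\sum_{k=2}^Na_kr^{k-1}z^k
\]
is univalent in $\DD$. If $x$ is uniform, then $P_x$ converges in distribution to $\ff$ in $C(\overline\DD)$, and its covering radius $\min_{|z|=1}|P_x|$ converges in distribution to $\min_{|z|=1}|\ff|$.
\end{corollary}

\begin{proof}
In $|z|\le r$, the distortion theorem gives $|f_x(z)-f_x(z')|\ge cN^{-2}|z-z'|$. The derivative of $f_x-x$ there is at most $\sum_{k>N}k^2r^{k-1}\le CN^{-7}$. This proves univalence, and shows that $\|P_x-f_x(r\cdot)/r\|\to0$. Now apply Theorem~\ref{main}.
\end{proof}

Let $V_N(Q)$ be the coefficient body of the functions $f\in S$ with $|f|<Q$. It occupies a share of $V_N$ that does not degenerate with the dimension.

\begin{theorem}
For all $Q>1$ outside an at most countable set,
\[
\lim_{N\to\infty}\frac{|V_N(Q)|}{|V_N|}=\mathbb P\{\|\ff\|<Q\},
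\]
and this number lies strictly between $0$ and $1$.
\end{theorem}

\begin{proof}
By \eqref{restr}, for $0<s<s'$,
\[
\int_s^{s'}\frac{|V_N(1/t)|}{|V_N|}\frac{dt}t=\mu_N\big(\BB\cap\{s<|x_1|<s'\}\big)\to\int_s^{s'}\mathbb P\{\|\ff\|<1/t\}\frac{dt}t.
\]
The integrands are monotone, so they converge at every continuity point of the limit.

With positive probability, the bridge stays in $(1+\eps)\DD$ and surrounds $\DD$. Then $\|\ff\|\le1+\eps$. With positive probability, it stays in $\Re w>-1$ and leaves $B(0,2Q)$. Then $\|\ff\|>Q$.
\end{proof}

\section{Connection with self-avoiding loops}

Werner \cite{W} proved that, up to a factor, there is exactly one nontrivial measure on simple plane loops whose restrictions to conformally equivalent domains correspond under conformal maps. It is also called the $\mathrm{SLE}_{8/3}$ loop measure. On loops surrounding $0$ it is characterized by \eqref{log}. So $\ff(\partial\DD)$ is a loop from this measure, scaled to have conformal radius 1. The measure is conjectured to be the scaling limit of self-avoiding lattice polygons. Theorem~\ref{main} proves an analogous statement in which the cutoff is the number of Taylor coefficients and self-avoidance is univalence.

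Known properties of this loop now become statements about $V_N$. The limiting boundary has Hausdorff dimension $4/3$ \cite{LSW}, and the law of its logarithmic capacity is known explicitly \cite{ACSW}. Chavez and Pickrell \cite{CP} gave a recursive procedure for the joint moments of the $A_k$, and proved that $\mathbb E|A_k|^2=1/k$. Since the coefficients are bounded, Theorem~\ref{main} yields a mean square counterpart of the inequality $|a_k|\le k$.

\begin{corollary}\label{mean}
For every $k\ge2$,
\[
\lim_{N\to\infty}\frac1{|V_N|}\int_{V_N}|a_k|^2=\frac1k.
\]
\end{corollary}

\section{Final conjectures}

The body $V_N$ is a projection of $S$, while the univalent polynomials of degree $N$ form a section of $S$. Composition with conformal maps does not preserve that section, and our proof does not apply to it.

\begin{conjecture}
A polynomial chosen uniformly from the normalized univalent polynomials of degree at most $N$ converges in distribution, locally uniformly in $\DD$, to a random function whose law has full support in $S$.
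\end{conjecture}

The proof of Theorem~\ref{main} uses compactness and gives no rate. The estimate \eqref{neck} suggests a power law.

\begin{conjecture}
There is $\alpha>0$ such that the mean over $V_N$ of any fixed polynomial in the $a_k$ and $\bar a_k$ differs from its limit by $O(N^{-\alpha})$.
\end{conjecture}

Since $V_2$ is the disc of radius 2, the mean of $|a_2|^2$ equals 2 for $N=2$. By Corollary~\ref{mean} it tends to $1/2$.

\begin{conjecture}
The mean of $|a_2|^2$ over $V_N$ is strictly decreasing in $N$.
\end{conjecture}

\end{document}
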